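\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\rk{\operatorname{rk}}

\begin{document}

\title[Convex polygons with few distinct distances]{Convex polygons and other low-crossing point sets with few distinct distances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{52C10, 11B30}

\begin{abstract}
We show that if $n$ points in convex position determine $D \leq n^{1+c}$ distinct distances, then they lie on $O(D/n)$ concentric circles, which is optimal up to the constant. For sets in convex position, this gives the superlinear lower bounds that Erd\H{o}s asked for in three settings: sets in which any four points determine at least five distances, isosceles-free sets, and sets in general position. It also proves a conjecture of Erd\H{o}s and Fishburn for large $n$. The main step is an inverse theorem for sets having a spanning path of low crossing number: if such a set has few distances, then it has many points on a circle or large additive energy. For unrestricted sets, the three questions of Erd\H{o}s remain open.
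\end{abstract}

\maketitle

\section{Introduction}

This note concerns the following question of Erd\H{o}s \cite[p. 35]{erdos-88}, which also appears as \cite[Problem 3]{dumitrescu} and is left open at the end of \cite{tao}:

\begin{question}[Erd\H{o}s]\label{quest}
Suppose that any four points of an $n$-point set $A \subset \R^2$ determine at least five distinct distances. Must the number of distances determined by $A$ grow faster than linearly in $n$?
\end{question}

Tao \cite{tao} constructed such sets with $O(n^2/\sqrt{\log n})$ distances, but every known lower bound is linear. Erd\H{o}s asked the same question for \emph{isosceles-free} sets, in which any three points determine three distances \cite[p. 149]{erdos-86}, and for sets in \emph{general position}, with no three points collinear and no four concyclic (see \cite{efpr}). The records for these two problems are $(1+\eta)n$ for a small $\eta>0$ \cite{pham-shen}, and $\lfloor n/3\rfloor+1$ \cite{agoston}. The common obstacle is that there is no description of the sets with a nearly linear number of distances.

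We give such a description for sets in convex position (vertex sets of strictly convex polygons), and a weaker one for a much larger class. This answers all three questions affirmatively for these sets. We do not settle any of them for arbitrary sets. Throughout, $D(A)$ is the number of distinct non-zero distances in $A$, and $E(A)$ is the additive energy, that is, the number of solutions to $a_1-a_2=a_3-a_4$ in $A$. The constants implied by $O()$, $\ll$, $\gg$ and $\asymp$ are absolute.

\begin{theorem}[Main theorem]\label{main-thm}
Let $c = 10^{-4}$ and let $n$ be sufficiently large. Suppose that a finite set $A \subset \R^2$ contains $n$ points in convex position, and that $D = D(A) \leq n^{1+c}$. Then there is a point $o$ such that $A \setminus \{o\}$ is covered by at most
$$ \frac{4D}{n} - 1 + n^{-c} $$
circles centered at $o$.
\end{theorem}

The order $D/n$ is optimal. Split a regular $n$-gon into $T$ regular $k$-gons, where $n=Tk$ and $k>2T$, and dilate these about their center by distinct factors close to $1$. The resulting set is in convex position, has at most $(T+1)n/2$ distances, and cannot be covered by a point and $T-1$ circles. For $T=1$ and $T=2$ it has at most $n/2$ and $3n/4$ distances respectively, so the constants $4$ and $-1$ are sharp in these cases.

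Altman \cite{altman} proved that a convex $n$-gon has at least $\lfloor n/2\rfloor$ distances, and the cases of equality were determined in \cite{altman}, \cite{fishburn}. Erd\H{o}s and Fishburn \cite{erdos-fishburn} conjectured the next case: for $m \geq 3$, the vertices of a convex $(2m+1)$-gon with exactly $m+1$ distances are vertices of a regular $(2m+2)$-gon or $(2m+3)$-gon. Momihara and Shinohara \cite{momihara} classified the sets with fewer than about $3n/4$ distances, assuming that the points lie on a circle. Theorem \ref{main-thm} replaces that assumption by convexity, and in particular proves the Erd\H{o}s--Fishburn conjecture for large $m$.

\begin{corollary}[Stability of Altman's theorem]\label{stability}
Let $n$ be sufficiently large. If $n$ points in convex position determine $D \leq \frac34 n - n^{1-c}$ distances, then they are vertices of a regular polygon with $2D$ or $2D+1$ sides.
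\end{corollary}

The example with $T=2$ shows that $\frac34$ cannot be increased.

Theorem \ref{main-thm} will be deduced from a statement about general sets. Define the \emph{crossing number} $t(P)$ of an $n$-point set $P$ to be the least $t \geq 1$ for which $P$ has an enumeration $p_1,\dots,p_n$ with the following property: for every closed disc centered at a point of $P$, there are at most $t$ indices $i$ such that the disc contains exactly one of $p_i,p_{i+1}$. One always has $t(P) \ll \sqrt n$, by a theorem of Chazelle and Welzl \cite{chazelle}. Call $P$ \emph{monotone} if it has an enumeration along which both coordinates are (weakly) monotone. Each of the above discs then cuts out an interval of indices, so $t(P) \leq 2$. Cutting a convex polygon at its extreme vertices in the four coordinate directions, we see that it is a union of four monotone sets.

\begin{theorem}[Inverse theorem for low-crossing sets]\label{inverse}
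Let $P \subset \R^2$ be an $n$-point set with $D(P) \leq Kn$, where $K \geq 1$, and put $L = K\, t(P)$. Then at least one of the following holds:
\begin{enumerate}[(a)]
\item some circle contains $\gg L^{-33} n$ points of $P$;
\item $E(P) \gg L^{-63} n^3$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Superlinear lower bounds]\label{superlinear}
Let $A \subset \R^2$ be an $n$-point set, with $n$ sufficiently large.
\begin{enumerate}[(i)]
\item If any four points of $A$ determine at least five distances, then $D(A) \gg n^{1+1/67}/t(A)$.
\item If $A$ is isosceles-free or in general position, then $D(A) \gg n \exp(c_0 (\log n)^{1/9})/t(A)$ for an absolute constant $c_0>0$.
\item If $A$ is in convex position with no four points concyclic, then $D(A) \gg n^{1+1/63}$.
\end{enumerate}
If $A$ is monotone or in convex position, then the factor $t(A)$ can be omitted from (i) and (ii).
\end{corollary}

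There are three close predecessors. Pach and de Zeeuw \cite{pach}, improving on Charalambides \cite{charalambides}, showed that $n$ points on an algebraic curve of bounded degree determine $\gg n^{4/3}$ distances unless the curve contains a line or a circle; our sets need not lie on any such curve. Konyagin, Passant and Rudnev \cite{kpr} proved that a set in convex position with few distinct \emph{angles} has many concyclic points. Pham and Shen \cite{pham-shen} obtained a qualitative superlinear bound for isosceles-free sets spread around a thin annulus, in a proof that also involves conics and isometries with many matches.

Several ingredients are borrowed. The gain from comparing neighboring points is the proximity method, used for instance in \cite{solymosi-zahl} and \cite{kpr}. The passage from many partial symmetries to a circle or additive structure originates with Elekes \cite{elekes}, and we follow the version that Mansfield and Passant \cite{mansfield} developed for sets with few \emph{triangles}. What we add is a way to extract these symmetries from distances alone. Three consecutive points of $P$ are at nearly the same distance from a typical point, so different consecutive triples must share many triples of distances, and this forces them to be congruent.

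We now turn to the proofs, beginning with the four incidence bounds that we will use.

\begin{lemma}\label{known} The following hold.
\begin{enumerate}[(i)]
\item \cite[Theorems 1.1, 1.2]{pach} Any $m$ points on a parabola, a hyperbola, or a non-circular ellipse determine $\gg m^{4/3}$ distances. The same bound holds for the distances between $m$ points on one circle and $m$ points on another, unless the circles are concentric.
\item \cite[Proposition 2.5]{guth-katz} If $Q \subset \R^2$ has $n$ points and $k \geq 2$, then $O(n^3/k^2)$ orientation-preserving isometries $h$ satisfy $|Q \cap hQ| \geq k$.
\item \cite[Theorem 2.1]{prrw} Let $G$ be a finite set of invertible maps $z \mapsto uz+v$ of $\C$, viewed as points $(u,v) \in \C^2$. Suppose that every complex line contains at most $M$ of these points, and that at most $M_0$ of them share a value of $u$. Then the equation $g_1^{-1}g_2 = g_3^{-1}g_4$ has $O(M_0^{1/2}|G|^{5/2} + M|G|^2)$ solutions in $G$.
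\item \cite{szekely}, \cite{enr} Let $\gamma$ be the graph of a strictly convex or strictly concave function on an interval. There are $O((NN')^{2/3}+N+N')$ incidences between $N$ points and $N'$ translates of $\gamma$.
\end{enumerate}
\end{lemma}

For a triple $\tau = (x_1,x_2,x_3)$ of distinct points and a point $y$, write
$$ d_\tau(y) = (|y-x_1|, |y-x_2|, |y-x_3|). $$
The map $d_\tau$ is at most two-to-one. Fix a set $P$ as in Theorem \ref{inverse}, and an enumeration $p_1,\dots,p_n$ attaining $t(P)$. For $1 \leq i,i' \leq n-2$, put $\tau_i = (p_i,p_{i+1},p_{i+2})$, and let $w(i,i')$ be the number of pairs $(y,y') \in P^2$ with $d_{\tau_i}(y) = d_{\tau_{i'}}(y')$. Thus $w(i,i') \leq 2n$. The crossing number enters only through the following lemma.

\begin{lemma}\label{pigeon}
Suppose that $n \geq 8$, and put $\alpha = 10^{-4}L^{-3}$. There is an index $i$ such that $w(i,i') \geq 2\alpha n$ for at least $\alpha n$ indices $i'$.
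\end{lemma}

\begin{proof}
List the distances in $P$ as $0 = r_0 < r_1 < \dots < r_D$, and write $\rk(r_j) = j$. For $y \in P$, the quantity
$$ J_i(y) = \bigl| \rk(|y-p_i|) - \rk(|y-p_{i+1}|) \bigr| $$
is the number of $0 \leq j < D$ for which the closed disc with center $y$ and radius $r_j$ contains exactly one of $p_i, p_{i+1}$. Hence $\sum_i J_i(y) \leq t(P) D \leq Ln$, and at most $n/8$ indices have $J_i(y) > 8L$. It follows that at least $n-2-n/4 \geq n/2$ indices $i$ have both $J_i(y) \leq 8L$ and $J_{i+1}(y) \leq 8L$. For these indices, $d_{\tau_i}(y)$ lies in the set
$$ \Omega = \{ (r_j,r_k,r_l) : |j-k| \leq 8L,\ |k-l| \leq 8L \}, $$
which has at most $(D+1)(16L+1)^2 \leq 600 L^3 n$ elements. So at least $n^2/2$ pairs $(i,y)$ are mapped into $\Omega$, and Cauchy--Schwarz gives
\begin{equation}\label{cs}
\sum_{i,i'} w(i,i') \geq \frac{(n^2/2)^2}{|\Omega|} \geq 4\alpha n^3.
\end{equation}
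The terms smaller than $2\alpha n$ contribute at most $2\alpha n^3$, and each remaining term is at most $2n$. Thus at least $\alpha n^2$ terms are at least $2\alpha n$, and the claim follows by pigeonholing in $i$.
\end{proof}

A standard computation\footnote{In the framework of \cite{guth-katz}, it corresponds to the fact that the common transversals of three skew lines form a regulus.} explains how two triples can share many distances.

\begin{lemma}\label{pins}
Let $\tau = (x_1,x_2,x_3)$ and $\tau' = (x'_1,x'_2,x'_3)$ be triples of distinct points, and consider the solutions $(y,y')$ to $d_\tau(y) = d_{\tau'}(y')$.
\begin{enumerate}[(i)]
\item If no isometry maps $\tau$ to $\tau'$, then all the points $y$ lie in the zero set of a single non-zero polynomial of degree at most two.
\item Otherwise, each solution has $y' = gy$ for one of the (at most two) isometries $g$ that map $\tau$ to $\tau'$.
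\end{enumerate}
\end{lemma}

\begin{proof}
For (ii), let $g\tau = \tau'$, so that $d_{\tau'}(gy) = d_{\tau'}(y')$. If $gy \neq y'$, then $\tau'$ lies on the perpendicular bisector of $gy$ and $y'$, and we compose $g$ with the reflection in that line.

For (i), translate the two triples so that $x_1 = x'_1 = 0$. The equations become $|y'|=|y|$ and
\begin{equation}\label{linear}
2 y' \cdot x'_k - |x'_k|^2 = 2 y \cdot x_k - |x_k|^2 \qquad (k=2,3).
\end{equation}
Suppose first that $x'_2,x'_3$ are linearly independent. Then \eqref{linear} is equivalent to $y' = \Lambda y$ for an affine map $\Lambda$, and $y$ is a zero of $|\Lambda y|^2 - |y|^2$. If this polynomial vanished identically, then we would have $|\Lambda y - x'_k| = |y-x_k|$ for all $y$ and $k=1,2,3$. Taking $y = x_j$ would give $\Lambda x_j = x'_j$ and then $|x'_j-x'_k| = |x_j-x_k|$, so the triples would be congruent.

Now suppose that $x'_3 = \lambda x'_2$, where $\lambda \neq 0,1$. Eliminating $y'$ from \eqref{linear} gives
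$$ 2y \cdot (x_3 - \lambda x_2) = |x_3|^2 - |x'_3|^2 - \lambda(|x_2|^2 - |x'_2|^2). $$
This holds identically only if $x_3 = \lambda x_2$ and $(\lambda^2-\lambda)(|x_2|^2-|x'_2|^2) = 0$, in which case the triples are again congruent.
\end{proof}

The next lemma is a variant of the theorem of Elekes on rich lines in grids (cf. \cite{elekes}, \cite{prrw}, \cite{mansfield}).

\begin{lemma}\label{rich}
Let $P \subset \R^2$ have $n$ points, and let $0<\beta \leq 1$ with $\beta^2 n \geq 4$. Suppose that there are at least $\beta n$ isometries $g$, all of the same orientation, with $|P \cap gP| \geq \beta n$. Then either some circle contains $\gg \beta^{11} n$ points of $P$, or $E(P) \gg \beta^{21} n^3$.
\end{lemma}

\begin{proof}
Identify $\R^2$ with $\C$. Let $Q = P$ if the isometries preserve orientation, and let $Q$ be the complex conjugate of $P$ otherwise. We then have a set $G$ of $N \geq \beta n$ maps $g(z) = uz+v$, with $|u|=1$ and $|P \cap gQ| \geq \beta n$. By Cauchy--Schwarz,
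$$ \sum_{g,g' \in G} |gQ \cap g'Q| \geq \sum_{p \in P} |\{ g \in G: p \in gQ\}|^2 \geq \beta^2 N^2 n. $$
Hence at least $\beta^2N^2/2$ pairs $(g,g')$ satisfy $|Q \cap g^{-1}g'Q| \geq \beta^2 n/2$. By Lemma \ref{known}(ii), the quotients $g^{-1}g'$ of these pairs take $O(n/\beta^4)$ values. A second application of Cauchy--Schwarz shows that $g_1^{-1}g_2 = g_3^{-1}g_4$ has $\gg \beta^8N^4/n \geq \beta^9N^3$ solutions in $G$. By Lemma \ref{known}(iii), either $\gg \beta^{18}N$ elements of $G$ share a value of $u$, or $\gg \beta^9 N$ elements of $G$ lie on a line $v = b - ua$ for some $a,b \in \C$.

In the first case, for this value of $u$ we have
$$ \beta^{21}n^3 \ll \sum_v |P \cap (uQ+v)|^2 \leq E(P)^{1/2}E(uQ)^{1/2} = E(P), $$
since the sum counts solutions to $p-p' = u(q-q')$ with $p,p' \in P$ and $q,q' \in Q$.

In the second case, we have $\gg \beta^{10}n$ maps $g(z) = b+u(z-a)$. Each sends at least $\beta n/2$ points of $Q \setminus \{a\}$ into $P$. So some $q \in Q \setminus \{a\}$ is sent into $P$ by $\gg \beta^{11}n$ of them. These images of $q$ are distinct, and they lie on the circle with center $b$ and radius $|q-a|$.
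\end{proof}

\begin{proof}[Proof of Theorem \ref{inverse}]
Since $E(P) \geq n^2$, we may assume that $n \geq C_0L^{63}$ for a large constant $C_0$. Let $\alpha$ and $i$ be as in Lemma \ref{pigeon}, and let $I$ be the set of $i'$ with $w(i,i') \geq 2\alpha n$. Thus $|I| \geq \alpha n$.

Suppose first that $\tau_{i'}$ is not congruent to $\tau_i$ for some $i' \in I$. By Lemma \ref{pins}(i), at least $\alpha n$ points of $P$ lie on a possibly degenerate conic. If this is a circle, then (a) holds. If it is any other non-degenerate conic, then Lemma \ref{known}(i) gives $(\alpha n)^{4/3} \ll Ln$, and so $n \ll L^{15}$, contrary to our assumption. In the remaining case, some line contains $m \geq \alpha n/2$ points of $P$. These points have at most $2D(P)+1 \leq 3Ln$ differences, so $E(P) \geq m^4/(3Ln) \gg L^{-13}n^3$, and (b) holds.

Otherwise, Lemma \ref{pins}(ii) provides for each $i' \in I$ an isometry $g$ with $g\tau_i = \tau_{i'}$ and $|P \cap gP| \geq \alpha n$. These isometries are distinct, because $gp_i = p_{i'}$, and at least half of them have the same orientation. The theorem now follows from Lemma \ref{rich} with $\beta = \alpha/2 \asymp L^{-3}$.
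\end{proof}

In convex position, the additive alternative cannot occur for large $n$.

\begin{lemma}\label{circle}
If $n$ points in convex position determine at most $Kn$ distances, where $K \geq 1$, then some circle contains $\gg K^{-63}n$ of them.
\end{lemma}

\begin{proof}
Pass to a monotone subset $P$ with at least $n/4$ points, so that Theorem \ref{inverse} applies with $L \leq 8K$. A strictly convex polygon does not have three parallel segments of equal length joining its vertices, since the ends of the middle one would lie on two sides of the parallelogram spanned by the others. Each non-zero vector is therefore a difference of points of $P$ in at most two ways, and $E(P) \leq 3|P|^2$. So either (a) holds, or $n \ll K^{63}$ and the claim is trivial.
\end{proof}

To get from one circle to the exact structure in Theorem \ref{main-thm}, we show that different pairs of concentric circles contribute almost disjoint sets of distances (see \cite{szdz}, \cite{mmps} for related estimates). Write $\Delta(q,X)$ for the set of non-zero distances from a point $q$ to a set $X$.

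\begin{lemma}\label{overlap}
Let $X,X'$ be subsets of the circles of radii $\rho,\rho'$ about the origin, each having at least $m \geq 2$ points and at most $D$ distances. Let $q,q'$ be points with $|q|=\sigma>0$ and $|q'|=\sigma'>0$. If the unordered pairs $\{\rho,\sigma\}$ and $\{\rho',\sigma'\}$ are different, then
$$ |\Delta(q,X) \cap \Delta(q',X')| \ll D^{4/3}m^{-2/3} + D^2m^{-2} + 1. $$
\end{lemma}

\begin{proof}
Let $\Theta \subset (-\pi,\pi]$ be the set of signed angles from $q$ to the points of $X$, measured at the origin, and define $\Theta'$ similarly. A non-zero chord length corresponds to at most four angle differences, so $|\Theta-\Theta|, |\Theta'-\Theta'| \leq 4D+1$. By the law of cosines, every common distance comes from a point of $\Theta \times \Theta'$ on the curve
$$ \Gamma = \{ (\theta,\theta') \in [-\pi,\pi]^2 : \cos\theta' = a\cos\theta + b \}, $$
where $a = \rho\sigma/(\rho'\sigma') > 0$ and $b = (\rho'^2+\sigma'^2-\rho^2-\sigma^2)/(2\rho'\sigma')$. The hypothesis says precisely that $(a,b) \neq (1,0)$.

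Apart from $O(1)$ points, $\Gamma$ consists of four reflected copies of $\Gamma \cap (0,\pi)^2$. If non-empty, this last set is the graph of an increasing function $f$ on an interval, with
$$ f'(\theta)^2 = \frac{a^2(1-x^2)}{1-(ax+b)^2}, \qquad x = \cos\theta. $$
As $(a,b) \neq (1,0)$, this rational function of $x$ is not constant. The numerator of its derivative has degree at most two, so the interval splits into at most three pieces on which $f'$ is strictly monotone. Thus $\Gamma$ is covered by $O(1)$ points and $O(1)$ graphs of strictly convex or strictly concave functions.

Let $\gamma$ be one of these graphs, and suppose that it contains $Z$ points of $\Theta \times \Theta'$. Put $N' = |\Theta||\Theta'| \geq m^2$. Each of the $N'$ translates $\gamma - (\theta,\theta')$, with $(\theta,\theta') \in \Theta \times \Theta'$, contains at least $Z$ of the $O(D^2)$ points of $(\Theta-\Theta) \times (\Theta'-\Theta')$. Lemma \ref{known}(iv) gives $ZN' \ll (D^2N')^{2/3} + D^2 + N'$, and the claim follows.
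\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
Let $B \subset A$ consist of $n$ points in convex position. Call a circle \emph{heavy} if it contains at least $m = n^{1-256c}$ points of $B$, and let $B_0$ be the set of points of $B$ on no heavy circle. If $|B_0| \geq n^{1-3c}$, then Lemma \ref{circle} with $K = n^{4c}$ gives a circle containing $\gg n^{1-255c}$ points of $B_0$. This circle would be heavy, which is absurd. Hence $|B_0| < n^{1-3c}$.

Since $m^{4/3} \geq n^{5/4}$ is much larger than $D$, Lemma \ref{known}(i) shows that all heavy circles have the same center $o$. In particular they are disjoint, so their number $s$ is at most $n^{256c}$.

Let $C_1,\dots,C_T$ be all the circles of positive radius centered at $o$ that meet $A$, ordered so that $n_i = |B \cap C_i|$ is non-increasing. The heavy circles are then $C_1,\dots,C_s$. Put $T' = \min(T, \lceil n^{256c} \rceil)$, so that $T' \geq s$. Choose $q_j \in A \cap C_j$, and consider the sets
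$$ \Delta_{ij} = \Delta(q_j, B \cap C_i) \qquad (1 \leq i \leq s, \quad i \leq j \leq T'). $$
Each distance from $q_j$ occurs at most twice on $C_i$, so $|\Delta_{ij}| \geq (n_i-1)/2$. There are $O(n^{512c})$ of these sets. By Lemma \ref{overlap}, any two of them with different indices have $O(n^{2/3+172c})$ common elements. As $\frac23+1196c < \frac45$, inclusion--exclusion yields
$$ D \geq \frac12 \sum_{i=1}^s (T'-i+1)n_i - O(n^{4/5}). $$
Both $T'-i+1$ and $n_i$ are non-increasing in $i$, so Chebyshev's sum inequality gives
$$ \sum_{i=1}^s (T'-i+1)n_i \geq \Bigl(T' - \frac{s-1}{2}\Bigr)\sum_{i=1}^s n_i \geq \frac{T'+1}{2}(n-n^{1-3c}). $$
Therefore $(T'+1)(1-n^{-3c}) \leq 4D/n + O(n^{-1/5})$. This first shows that $T' \ll n^c$, whence $T'=T$. It then gives $T+1 \leq 4D/n + O(n^{-2c})$, as required.
\end{proof}

It remains to deduce the two corollaries.

\begin{proof}[Proof of Corollary \ref{stability}]
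Let $A$ be the given set. By Theorem \ref{main-thm}, $A \setminus \{o\}$ lies on one circle centered at $o$. If $o$ were a vertex, the other vertices would lie on an arc shorter than a semicircle, and the first of them would determine $n-2 > D$ distances. So $A$ lies on the circle, and its set of angles $\Theta \subset \R/2\pi\Z$ satisfies $|\Theta-\Theta| \leq 2D+1 < 3n/2$.

We finish with a well-known argument of Freiman. If $d = \theta-\theta'$ with $\theta,\theta' \in \Theta$, then $\Theta-\theta$ and $\Theta-\theta'$ both lie in $\Theta-\Theta$, so $|\Theta \cap (\Theta+d)| > n/2$. Any two sets of the form $\Theta \cap (\Theta+d)$ with $d \in \Theta - \Theta$ therefore meet, which shows that $\Theta-\Theta$ is closed under subtraction. It is thus a finite subgroup, of order $N$ say. So $A$ lies in a regular $N$-gon, and $D = \lfloor N/2 \rfloor$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{superlinear}]
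In all cases, a circle centered at a point of $A$ contains at most three points of $A$, so $D(A) \gg n$. We may therefore take $K \asymp D(A)/n$. Part (iii) is then immediate from Lemma \ref{circle}. For (i) and (ii) we bound $L = K\,t(A)$ from below; the last assertion of the corollary follows by passing to a monotone subset.

For (i), let $g$ be a translation or a rotation, and suppose that $x,gx,y,gy$ are four distinct points of $A$ with $|x-gx| = |y-gy|$. Since also $|x-y| = |gx-gy|$, these points determine at most four distances, which is forbidden. Applied to translations, this shows that each non-zero vector is a difference in at most two ways, so $E(A) \leq 3n^2$. Applied to rotations about the center of a circle, it shows that each distance is attained by at most three pairs of points of $A$ on that circle. Hence every circle contains $O(\sqrt{Ln})$ points of $A$. Alternative (a) of Theorem \ref{inverse} now gives $L \gg n^{1/67}$, and alternative (b) gives $L \gg n^{1/63}$.

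For (ii), we use the following bound. If a finite subset $X$ of $\R$ or $\R^2$ contains no non-trivial three-term progression, then
\begin{equation}\label{roth}
|X-X| \gg |X| \exp(c_1 (\log |X|)^{1/9})
\end{equation}
for an absolute constant $c_1>0$. This follows by inserting the Bloom--Sisask refinement \cite{bloom} of the Kelley--Meka theorem into an inequality of Ruzsa \cite{ruzsa}.

We may assume that $L \leq n^{\eta}$ for a small constant $\eta>0$. If (b) holds, the Balog--Szemer\'edi--Gowers theorem \cite[\S 2.5]{tao-vu} gives a set $X \subset A$ with $|X| \geq \sqrt n$ and $|X-X| \ll L^{O(1)}|X|$. Neither hypothesis on $A$ allows a three-term progression. If (a) holds, then $A$ is not in general position, so it is isosceles-free. Take an arc of angle $2\pi/3$ holding at least a third of the points of $A$ on the circle, and let $X \subset \R$ be the set of their angles. Then $X$ has no three-term progression, $|X| \geq \sqrt n$, and $|X-X| \leq 2D(A)+1 \ll L^{34}|X|$. In both cases \eqref{roth} gives the required lower bound on $L$.
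\end{proof}

\begin{remark}
The bound in Corollary \ref{superlinear}(ii) has the right shape. Placing Behrend's progression-free set \cite{behrend} on a short circular arc gives an isosceles-free set in convex position with $n\exp(O(\sqrt{\log n}))$ distances. Erd\H{o}s, F\"uredi, Pach and Ruzsa \cite{efpr} obtained the same bound in general position, using a generic projection of a set of lattice points with few differences. That projection can be taken close to a map of rank one, which makes the image monotone. Thus no power saving is possible for monotone sets in general position, in contrast to part (iii).
\end{remark}

\begin{remark}
Question \ref{quest} remains open in general. By Corollary \ref{superlinear}(i), a counterexample must have crossing number $\gg n^{1/67}$, and its monotone or convex subsets must have $O(n^{67/68})$ points. We have not optimized these exponents, but the method cannot reach all sets. When $t(P) \asymp \sqrt n$, the set $\Omega$ in Lemma \ref{pigeon} can have $\gg n^2$ elements, and \eqref{cs} no longer forces $w(i,i')$ to be large on average. We also do not know whether the upper bound $o(n^2)$ of \cite{tao} can be attained by sets in convex position.
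\end{remark}

\end{document}
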